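\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\one}{{\mathbf 1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Distances in self-affine sets]{Falconer's distance problem for self-affine sets: the threshold is one in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every self-affine set in $\R^d$ of Hausdorff dimension greater than $1$ determines a set of distances of positive length. No separation or irreducibility is assumed, and the number $1$ cannot be lowered. For general sets the threshold is $d/2$. The result comes from a version of Marstrand's projection theorem, positive length included, for arbitrary Borel sets and directions drawn from a fractal measure. As in the work of Bond and Volberg on Buffon's needle, a Blaschke estimate confines the small values of an entire function to a few short intervals, and moving the direction then rules out resonance. Our sets have no product structure, and a martingale replaces the Riesz product.
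\end{abstract}
\maketitle

\section{{\bf Introduction}}\label{sec:intro}

A compact set $K\subset\R^d$ is self-affine if $K=\bigcup_i\varphi_i(K)$ for finitely many invertible affine contractions $\varphi_i$. Familiar examples are self-similar sets, carpets and sponges. Positive weights $p_i$ with sum $1$ determine a self-affine measure $\nu=\sum_ip_i\,\varphi_i\nu$, whose support is $K$. For $E\subset\R^d$ and $y\in\R^d$ put
$$\Delta_y(E)=\{|x-y|:x\in E\},\qquad \Delta(E)=\bigcup_{y\in E}\Delta_y(E).$$
Falconer \cite{F} asked how large the Hausdorff dimension $\dim E$ must be to force $\Delta(E)$ to have positive length. His conjecture that $\dim E>d/2$ suffices was recently proved in \cite{OAI}; see also \cite{ILLLR}. The examples showing that $d/2$ is sharp are made of lattices placed at very sparse scales, and they look nothing like a self-affine set. So one may ask for the correct threshold in the self-affine class, and whether it grows with $d$ at all.

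Earlier results in this direction give $\dim\Delta(K)=1$. This was shown by Orponen \cite{O} for planar self-similar sets of positive length, by Ferguson, Fraser and Sahlsten \cite{FFS} for certain planar carpets, and by B\'ar\'any \cite{B} for rotation-free self-similar sets in $\R^3$ of dimension greater than $1$. Shmerkin and Wang \cite{SW} proved it for sets whose Hausdorff and packing dimensions both equal $d/2$.

The problem is one about projections. For $\theta\in\R^d$ and $(s,x)\in\R\times\R^d$ let $\pi_\theta(s,x)=s+\theta\cdot x$. Then
\begin{equation}\label{lift}
|x-y|^2=\pi_y(|x|^2,-2x)+|y|^2 .
\end{equation}
What is needed is Marstrand's theorem for directions $\theta\in K$, although $K$ may be far smaller than the classical bounds for exceptional sets.

Projection theorems for thin sets of directions are known for nondegenerate curves \cite{GGW,H}. Orponen and Shmerkin \cite{OS} and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} recently proved Marstrand-type estimates for uniformly perfect measures of directions in the plane. In higher dimensions they treat measures that are locally non-concentrated near Schubert cycles at every scale. This is the closest work to ours. To our knowledge its conclusions concern dimension, whereas positive length requires a gain at high frequencies. A second obstacle is that small pieces of a self-affine set are usually almost flat. For self-similar sets with dense rotations, positive volume of all linear projections was obtained by Jin and Sahlsten \cite{JS}.

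Our starting point is the method of Bond and Volberg \cite{BV}, which builds on \cite{NPV}. They had to exclude resonance between the factors of the Fourier transform of a projected Cantor measure. They continued the factors into the complex plane, used a Blaschke estimate to cover the \emph{set of small values} by a few short intervals, and then let the direction move to show that these intervals do little harm. We apply the same idea to resonance between two pieces of an arbitrary measure.

Here is the heuristic. Suppose a measure of dimension greater than $1$ has a projection that oscillates noticeably at wavelength $r$. A typical fibre of thickness $r$ meets many $r$-balls of the measure. Merge these balls into longer and longer cells. The relative amplitude of the oscillation of a cell is a bounded martingale, so at most steps it barely changes. Hence the cells being merged oscillate in phase. Now change $\theta$ slightly, at the right depth of the fractal. Each of two such cells keeps its profile, but one slides past the other by about a wavelength. They remain in phase only when the shift belongs to the set of small values of an entire function, and this is improbable.

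The combination of martingale convergence with a perturbation of carefully chosen size recalls the exponential drift of Benoist and Quint \cite{BQ}. By itself it gives no rate. We get a power gain by rescaling and iterating an $L^p$ inequality, as in the decoupling arguments that began with Wolff \cite{W}, but with $p$ close to $1$.

The directions we can handle are the following. Let $\B$ be the closed unit ball of $\R^d$. A \emph{slab of half-width $r$} is a set $\{y:|y\cdot e-t|\le r\}$ with $|e|=1$.

\begin{defn}
Let $0<\kappa<1/10$. A \emph{$\kappa$-pattern} is a finite list of affine maps $h_i(y)=a_i+D_iy$, with probabilities $p_i\ge\kappa$ of sum $1$, such that
\begin{enumerate}
\item[(a)] $h_i(\B)\subset\B$, and $\kappa|y|\le|D_iy|\le|y|/10$ for all $y$;
\item[(b)] no slab of half-width $\kappa$ meets all the ellipsoids $h_i(\B)$.
\end{enumerate}
In a \emph{$\kappa$-cascade} one draws maps $h^{(1)},h^{(2)},\dots$ in turn, each from a $\kappa$-pattern determined by the previous draws. With $g_n=h^{(1)}\circ\dots\circ h^{(n)}$, the ellipsoids $g_n(\B)$ shrink to a random point $\theta$. A \emph{cascade measure} is the law of $\theta$, or its image under an invertible affine map.
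\end{defn}

The ellipsoids may overlap and may become arbitrarily eccentric. Every self-affine measure not supported in a hyperplane is a cascade measure (Lemma \ref{examples}). Our main result is this.

\begin{theorem}\label{main1}
Let $K\subset\R^d$ be self-affine with $\dim K>1$. Then $\Delta(K)$ has positive length. In fact $\Delta_y(K)$ has positive length for almost every $y$ with respect to any self-affine measure of the system defining $K$.
\end{theorem}

The threshold $1$ is sharp; see Section \ref{discu}. Only the point $y$ has to come from a structured set.

\begin{theorem}\label{main2}
Let $\nu$ be a cascade measure on $\R^d$, and let $E\subset\R^d$ be Borel. For $\nu$-almost every $y$ we have $\dim\Delta_y(E)=\min(1,\dim E)$, and if $\dim E>1$ then $\Delta_y(E)$ has positive length.
\end{theorem}

\begin{theorem}\label{main3}
Let $\nu$ be a cascade measure on $\R^d$, and let $\Gamma\subset\R^{1+d}$ be Borel. For $\nu$-almost every $\theta$ we have $\dim\pi_\theta\Gamma=\min(1,\dim\Gamma)$, and if $\dim\Gamma>1$ then $\pi_\theta\Gamma$ has positive length.
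\end{theorem}

Thus $\dim E>1$ is enough in Falconer's problem as soon as $E$ carries one cascade measure, of however small dimension. This applies to every set that contains a hyperplane diffuse set in the sense of \cite{BFKRW} (Lemma \ref{examples} again). For $d=1$, Theorem \ref{main3} says that a planar Borel set of dimension greater than $1$ has a projection of positive length for almost every slope in the middle-third Cantor set. When the ellipsoids are balls, the dimension statements should be credited to \cite{OS,CSWZ}. Our proof does not use those papers.

\section{{\bf The Fourier-analytic part}}\label{sec:fourier}

\subsection{The setup}
The constants $c,C>0$ may change from line to line. Unless we say otherwise, they depend only on $d$, $\kappa$ and three Schwartz functions which we now fix. With $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$, take $\chi,\psi$ on $\R$ and $\phi$ on $\R^d$ such that:
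\begin{itemize}
\item $\hat\chi$ is real, is supported in $[1/2,2]$, and $\sum_{j\in\Z}\hat\chi(2^{-j}\xi)=1$ for $\xi>0$;
\item $\hat\psi=1$ on $[1/2,2]$, and $\hat\psi$ is supported in $[1/4,4]$;
\item $\hat\phi(\zeta)=1$ for $|\zeta|\le3$, and $\hat\phi(\zeta)=0$ for $|\zeta|\ge4$.
\end{itemize}
Write $\chi_R(t)=R\chi(Rt)$. The probability density $\Phi(t)=1/(\pi(1+t^2))$ satisfies
\begin{equation}\label{Phi}
|\psi|+|\psi'|+|\Phi'|\le C\Phi,\qquad \Phi(t+u)\le2(1+u^2)\Phi(t).
\end{equation}

For a $\kappa$-cascade, let $\omega$ denote the sequence of draws. Write $g_n(y)=\theta_n+B_ny$, with $g_0$ the identity, and let $A_n$ be the transpose of $B_n$. Define $\eta_n\in\B$ by $\theta=g_n(\eta_n)$. Given the first $n$ draws, $\eta_n$ is the limit of another $\kappa$-cascade. For $z=(s,x)$ and $j\le n$ we have
\begin{equation}\label{split}
\pi_\theta z=\pi_{\theta_n}z+\eta_n\cdot A_nx,
\end{equation}
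\begin{equation}\label{norms}
\kappa^{n-j}|A_jx|\le|A_nx|\le10^{j-n}|A_jx|.
\end{equation}

All our results come from the following estimate.

\begin{theorem}\label{freq}
For every $\e>0$ there is $p=p(d,\kappa,\e)\in(1,2)$ with the following property. Let $\theta$ be the limit of a $\kappa$-cascade. Let $\mu$ be a probability measure on the unit ball of $\R^{1+d}$ with $\mu(B(z,r))\le C_\mu r^\alpha$ for all $z,r$. Then
$$\E\,\|\chi_R*\pi_\theta\mu\|_p^p\le C'R^{(p-1)(1-\alpha+\e)},\qquad R\ge1,$$
where $C'$ does not depend on $R$.
\end{theorem}

\subsection{Initial reductions}

\begin{proof}[Theorem \ref{freq} implies Theorem \ref{main3}]
Since $\pi_{a+B\theta}(s,x)=\pi_\theta(s+a\cdot x,B^Tx)$, we may assume that $\nu$ is the law of $\theta$ itself. Let $0<\alpha<\dim\Gamma$. After a dilation, Frostman's lemma \cite{M} gives a measure $\mu$ as in Theorem \ref{freq}, supported on a compact subset of $\Gamma$. For a fixed Schwartz function $k_0$ we have, in the sense of distributions,
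\begin{equation}\label{LP}
\pi_\theta\mu=k_0*\pi_\theta\mu+\sum_{j\ge0}2\operatorname{Re}\,(\chi_{2^j}*\pi_\theta\mu).
\end{equation}
If $\dim\Gamma>1$, choose $\alpha$ and $\e$ with $\alpha>1+\e$. Then the $L^p$ norms of the terms are almost surely summable. So $\pi_\theta\mu$ has a density, and $\pi_\theta\Gamma$ has positive length.

Now let $\dim\Gamma\le1$. By the Borel--Cantelli lemma, almost surely
$$\|\chi_R*\pi_\theta\mu\|_p^p=O\big(R^{(p-1)(1-\alpha+2\e)}\big)$$
for dyadic $R$. Take a Schwartz function $k\ge\one_{[-1,1]}$ with $\hat k$ compactly supported. By \eqref{LP}, the same bound holds with $k$ in place of $\chi$. By H\"older's inequality, a union of at most $R^{\alpha-3\e}$ intervals of length $1/R$ then has $\pi_\theta\mu$-measure $O(R^{-\e(1-1/p)})$. This is summable over dyadic $R$, so $\pi_\theta\mu$ vanishes on sets of dimension less than $\alpha-3\e$. Let $\alpha\to\dim\Gamma$ and $\e\to0$. The opposite inequality holds because $\pi_\theta$ is Lipschitz.
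\end{proof}

Theorem \ref{main2} follows from \eqref{lift}, since $x\mapsto(|x|^2,-2x)$ is locally bi-Lipschitz, as is the square root on $(0,\infty)$. For Theorem \ref{main1}, note that the maps $\varphi_i$ preserve the affine hull of $K$. Working inside that hull, we may assume that $K$ lies in no hyperplane. Then Lemma \ref{examples} and Theorem \ref{main2} apply with $E=K$.

Next we reduce Theorem \ref{freq} to an inequality involving a bounded number of draws. For an invertible affine map $g(y)=a+By$ and $F\in L^1(\R^{1+d})$, put
$$T_gF(t,v)=\iint\psi(t-s-a\cdot x)\,\phi(v-B^Tx)\,F(s,x)\,ds\,dx .$$
Equivalently,
\begin{equation}\label{That}
\widehat{T_gF}(\xi,\zeta)=\hat\psi(\xi)\,\hat\phi(\zeta)\,\hat F(\xi,\xi a+B\zeta).
\end{equation}
Write $T_n=T_{g_n}$. Since $|\det B_n|\ge\kappa^{dn}$, there are $C_0,C_1\ge1$ such that
\begin{equation}\label{trivial}
\|T_nF\|_1\le C_0\|F\|_1,\qquad\|T_nF\|_\infty\le e^{C_1n}\|F\|_\infty,\qquad n\ge1 .
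\end{equation}

Suppose $\hat F$ vanishes unless $\xi\in[1/2,2]$. Let $h(y)=a'+Dy$ with $|a'|\le1$ and $\|D\|\le1/10$. For such $\xi$ and for $|\zeta|\le4$ we have $\hat\psi(\xi)=\hat\phi(\xi a'+D\zeta)=1$. So \eqref{That} gives
\begin{equation}\label{compose}
T_hT_gF=T_{g\circ h}F .
\end{equation}

\begin{prop}\label{onestep}
For every $\e\in(0,1)$ there are $n\ge1$ and $p\in(1,2)$ such that, for every $\kappa$-cascade and every $F\in L^1\cap L^\infty$,
$$\E\,\|T_nF\|_p^p\le e^{2\e n(p-1)}\|F\|_p^p .$$
\end{prop}

\begin{proof}[Proposition \ref{onestep} implies Theorem \ref{freq}]
In this proof the constants may depend on everything except $R$ and $\omega$. Let $\mu_R$ be the image of $\mu$ under dilation by $R$, and let $F=(\chi\otimes\phi)*\mu_R$. Then $\|F\|_1\le C$ and $\|F\|_\infty\le CR^{-\alpha}$, so $\|F\|_p^p\le CR^{-\alpha(p-1)}$.

Let $m$ be the least positive multiple of $n$ with $10^m\ge R$, and put $G=T_mF$. By \eqref{compose} we may apply Proposition \ref{onestep} to each block of $n$ draws, conditionally on the earlier ones. As $e^2<10$, this gives
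\begin{equation}\label{Gnorm}
\E\,\|G\|_p^p\le e^{2\e m(p-1)}\|F\|_p^p\le CR^{(p-1)(\e-\alpha)} .
\end{equation}
By \eqref{That}, $\hat G(\xi,\zeta)=\hat\chi(\xi)\hat\phi(\zeta)\hat\mu_R(\xi,\xi\theta_m+B_m\zeta)$. Inverting this formula, and also setting $\zeta=\xi\eta_m$ in it, we get
$$G(t,v)=\int\chi(t-s-\theta_m\cdot x)\,\phi(v-A_mx)\,d\mu_R(s,x),$$
$$\chi*\pi_\theta\mu_R(t)=\int G(t-\eta_m\cdot v,v)\,dv .$$
On the support of $\mu_R$ we have $|A_mx|\le1$. Hence $\|G(\cdot,v)\|_p$ decays faster than any power of $|v|$, uniformly in $R$ and $\omega$. Split the last integral at $|v|=R^\e$ and use the inequalities of Minkowski and H\"older:
$$\|\chi*\pi_\theta\mu_R\|_p^p\le CR^{d\e(p-1)}\|G\|_p^p+CR^{-\alpha}.$$
Finally, $\|\chi_R*\pi_\theta\mu\|_p^p=R^{p-1}\|\chi*\pi_\theta\mu_R\|_p^p$. With \eqref{Gnorm} this proves Theorem \ref{freq}, with $(d+1)\e$ in place of $\e$.
\end{proof}

\subsection{Proposition \ref{onestep}: the estimate on large values}
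It is enough to know that $T_n$ rarely turns a bounded function into an exponentially large one. No rate is required.

\begin{prop}\label{large}
For any $\e,\delta>0$ there are arbitrarily large $n$ such that, for every $\kappa$-cascade and every $F\in L^1$ with $|F|\le1$,
$$\E\int\big(|T_nF|-e^{\e n}\big)_+\le\delta\,\|F\|_1 .$$
\end{prop}

\begin{proof}[Proposition \ref{large} implies Proposition \ref{onestep}]
Choose $\Lambda$ with $e^{\e\Lambda}\ge4(1+C_0)$, and put $\delta=e^{-C_1\Lambda}$. Take $n>\Lambda$ from Proposition \ref{large}. Set $\tau=\Lambda/n$ and $p=1+\tau$.

For $\lambda>0$ write $F=F_1+F_2+F_3$, cutting where $|F|$ crosses the levels $\frac\lambda2e^{-C_1n}$ and $\frac\lambda2e^{-\e n}$. The smallest part satisfies $|T_nF_1|\le\lambda/2$ by \eqref{trivial}. So
$$(|T_nF|-\lambda)_+\le(|T_nF_2|-\lambda/2)_++|T_nF_3| .$$
Apply Proposition \ref{large} to $2\lambda^{-1}e^{\e n}F_2$, and \eqref{trivial} to $F_3$:
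$$\E\int(|T_nF|-\lambda)_+\le\delta\int_{\{2e^{C_1n}|F|>\lambda\}}|F|+C_0\int_{\{2e^{\e n}|F|>\lambda\}}|F| .$$
Now use the identity $u^p=p\tau\int_0^\infty\lambda^{\tau-1}(u-\lambda)_+\,d\lambda$. It yields
$$\E\,\|T_nF\|_p^p\le p\,2^\tau\big(\delta e^{C_1\Lambda}+C_0e^{\e\Lambda}\big)\|F\|_p^p\le e^{2\e\Lambda}\|F\|_p^p ,$$
and $\Lambda=n(p-1)$.
\end{proof}

\subsection{Proposition \ref{large}: cutting into cells}\label{subsec:cells}
We need nested partitions of $\R^d$ adapted to the norms $|A_n\,\cdot\,|$. Taking integer parts coordinatewise, define
$$J_0(x)=\lfloor x\rfloor,\qquad J_n(x)=A_n^{-1}\lfloor A_nJ_{n-1}(x)\rfloor .$$
The level sets $Q$ of $J_n$ are the \emph{$n$-cells}, and $x_Q$ denotes the value of $J_n$ on $Q$. The $n$-cells depend only on the first $n$ draws. Each is a union of $(n-1)$-cells, and the $0$-cells are unit cubes. Summing a geometric series with the help of \eqref{norms}, we obtain
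\begin{equation}\label{diam}
|A_n(x-J_j(x))|\le2\sqrt d\;10^{j-n},\qquad j\le n .
\end{equation}
Distinct $j$-cells give distinct points $A_jx_Q\in\Z^d$. So \eqref{norms} and \eqref{diam} have two consequences:
\begin{equation}\label{count1}
\text{an $n$-cell contains at most $C^{\ell}$ of the $(n-\ell)$-cells;}
\end{equation}
\begin{equation}\label{count2}
\text{a set $\{x:|A_j(x-x_0)|\le1\}$ meets at most $C$ of the $j$-cells.}
\end{equation}

For a cell $Q$, define its oscillation and its mass along the fibre over $t$ by
\begin{equation}\label{fm}
\begin{split}
f_Q(t)&=\int_{\R\times Q}\psi(t-\pi_\theta z)\,F(z)\,dz,\\
m_Q(t)&=\int_{\R\times Q}\Phi(t-\pi_\theta z)\,|F(z)|\,dz .
\end{split}
\end{equation}
By \eqref{Phi}, $|f_Q|\le Cm_Q$. The next proposition says that this bound is wasteful wherever the mass is large. It is proved in Section \ref{sec:comb}.

\begin{prop}\label{cancel}
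For any $\e,\delta>0$ there are arbitrarily large $N$ such that, for every $\kappa$-cascade and every $F\in L^1$ with $|F|\le1$,
$$\E\sum_{N\text{-cells }Q}\ \int_{\{m_Q>e^{\e N}\}}|f_Q(t)|\,dt\le\delta\,\|F\|_1 .$$
\end{prop}

\begin{proof}[Proposition \ref{cancel} implies Proposition \ref{large}]
Let $n=N+L_0$, where $L_0$ is chosen below. For an $N$-cell $Q$ put $t_Q=t+\eta_n\cdot A_nx_Q$. If $z=(s,x)$ with $x\in Q$, then \eqref{split} and \eqref{diam} give
$$t-\pi_{\theta_n}z=t_Q-\pi_\theta z+O(10^{-L_0}),\qquad A_nx=A_nx_Q+O(10^{-L_0}).$$
Therefore, with $\Psi(v)=(1+|v|)^{-d-1}$,
$$|T_nF(t,v)|\le C\sum_Q\Psi(v-A_nx_Q)\Big(|f_Q(t_Q)|+10^{-L_0}m_Q(t_Q)\Big).$$
The terms containing $m_Q$ have total integral at most $C10^{-L_0}\|F\|_1$. Fix $L_0$ so that this is at most $\frac\delta2\|F\|_1$.

The points $A_nx_Q$ are $\kappa^{L_0}$-separated. So the terms $|f_Q(t_Q)|$ with $m_Q(t_Q)\le e^{\e N/2}$ contribute at most $C\kappa^{-dL_0}e^{\e N/2}$ at every point $(t,v)$. For large $N$ this is less than $e^{\e n}$. The remaining terms have expected integral at most $\frac\delta2\|F\|_1$, by Proposition \ref{cancel} with the parameters $\e/2$ and $c\delta$.
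\end{proof}

\section{{\bf Combinatorial part}}\label{sec:comb}

Here we derive Proposition \ref{cancel} from a non-resonance lemma, whose proof is left to Section \ref{sec:complex}. We may assume $\|F\|_1>0$.

Let $Z\in\R^{1+d}$ be a random point with density $|F|/\|F\|_1$, and let $X$ be its $\R^d$-component. Let $W\in\R$ have density $\Phi$. Take $\omega,Z,W$ independent, and put
$$Y=\pi_\theta Z+W .$$
Let $Q_n$ be the $n$-cell containing $X$. The $\sigma$-algebras $\G_n=\sigma(\omega,Y,Q_n)$ decrease with $n$. Given $\omega$, the pair $(Q_n,Y)$ has density $m_Q(t)/\|F\|_1$. Given $\G_n$, the point $Z$ has density
\begin{equation}\label{cond}
\frac{\Phi(Y-\pi_\theta z)\,|F(z)|}{m_{Q_n}(Y)},\qquad z\in\R\times Q_n .
\end{equation}
It follows that the relative amplitudes
$$M_n=\frac{f_{Q_n}(Y)}{m_{Q_n}(Y)}$$
satisfy $|M_n|\le C$ and $\E[M_j\mid\G_n]=M_n$ for $j\le n$. By orthogonality of martingale differences,
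\begin{equation}\label{mart}
\sum_{n=L}^N\E\,|M_{n-L}-M_n|^2\le CL\qquad\text{for all }1\le L\le N .
\end{equation}

For a given $n$, let $Z^*$ be a second point with the conditional law \eqref{cond}, independent of $Z$ given $\G_n$. Define $X^*$, $Q_j^*$ and $M_j^*$ from $Z^*$, using the same $\omega$ and $Y$. The lemma says that two well separated subcells of $Q_n$ seldom have the same sizeable amplitude.

\begin{lemma}\label{nonres}
For any $\sigma,\beta>0$ there are $\gamma\in(0,\sigma)$ and $L\ge1$, depending only on $d,\kappa,\sigma,\beta$, such that for all $n\ge L$
$$\PP\Big(|A_n(X-X^*)|\ge\sigma,\ \ |M_{n-L}|\ge\sigma,\ \ |M_{n-L}-M^*_{n-L}|\le\gamma\Big)\le\beta .$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{cancel}]
Let $N$ be a multiple of an integer $\ell$, which is chosen below in terms of $d,\kappa,\e,\delta$. Put $\mathcal H=\{m_{Q_N}(Y)>e^{\e N}\}\in\G_N$. Suppose the inequality fails for some cascade and some $F$. This means that
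$$\E\big[|M_N|\one_{\mathcal H}\big]>\delta .$$
We will bound $N$ in terms of $d,\kappa,\e,\delta$.

\smallskip
\emph{Step 1: the amplitude stays large with positive probability.} Let $\mathcal E$ be the part of $\mathcal H$ on which $|M_j|\ge\delta/2$ for all $0\le j\le N$. Run the martingale $M_N,M_{N-1},\dots,M_0$, and stop it when its modulus first falls below $\delta/2$. Optional stopping gives $\delta<\delta/2+C\,\PP(\mathcal E)$. Hence $\PP(\mathcal E)\ge c\delta$.

\smallskip
\emph{Step 2: separated subcells are merged at many steps.} For $n\in\mathcal N=\{\ell,2\ell,\dots,N\}$ put
$$I_n=\log\frac{m_{Q_n}(Y)}{m_{Q_{n-\ell}}(Y)}\ge0 .$$
Since $|F|\le1$ and $Q_0$ is a unit cube, we have $m_{Q_0}\le1$. So $\sum_{n\in\mathcal N}I_n\ge\e N$ on $\mathcal H$. By Step 1,
\begin{equation}\label{entlow}
\sum_{n\in\mathcal N}\E\big[I_n\one_{\{|M_n|\ge\delta/2\}}\big]\ge c\delta\e N .
\end{equation}

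Now $\E[I_n\mid\G_n]$ is the Shannon entropy of the conditional law of $Q_{n-\ell}$. Let $\mathcal S_n=\{|A_{n-\ell}(X-X^*)|>1\}$. For a fixed value of $X^*$, divide the $(n-\ell)$-cells in $Q_n$ into those that meet $\{x:|A_{n-\ell}(x-X^*)|\le1\}$ and the rest. The first class has at most $C$ members, by \eqref{count2}. The second has at most $C^\ell$ members, by \eqref{count1}, and its probability is at most $\PP(\mathcal S_n\mid\G_n,X^*)$. Averaging over $X^*$, we find
$$\E[I_n\mid\G_n]\le C+C\ell\;\PP(\mathcal S_n\mid\G_n).$$
Insert this in \eqref{entlow}, and fix $\ell$ large compared with $1/(\delta\e)$. For some $\beta=\beta(d,\kappa,\e,\delta)>0$ we get
\begin{equation}\label{many}
\sum_{n\in\mathcal N}\PP\big(\mathcal S_n\cap\{|M_n|\ge\delta/2\}\big)\ge2\beta\,\frac N\ell .
\end{equation}

\smallskip
\emph{Step 3: such steps move the martingale.} Take $\gamma$ and $L$ from Lemma \ref{nonres}, with this $\beta$ and with $\sigma=\min(\kappa^\ell,\delta/4)$. Let $n\ge L$. On $\mathcal S_n$ we have $|A_n(X-X^*)|\ge\sigma$, by \eqref{norms}. If in addition $|M_n|\ge\delta/2$, and both $M_{n-L}$ and $M^*_{n-L}$ are within $\gamma/2$ of $M_n$, then the event of Lemma \ref{nonres} occurs. The variables $M_{n-L}$ and $M^*_{n-L}$ have the same law given $\G_n$, so
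$$\PP\big(\mathcal S_n\cap\{|M_n|\ge\delta/2\}\big)\le\beta+\frac8{\gamma^2}\,\E\,|M_{n-L}-M_n|^2 .$$
Sum over $n\in\mathcal N$, bounding the terms with $n<L$ by $1$. By \eqref{mart} and \eqref{many},
$$\beta\,\frac N\ell\le L+\frac{CL}{\gamma^2}.$$
This bounds $N$. So the proposition holds for all sufficiently large multiples of $\ell$.
\end{proof}

\section{{\bf The complex analytic part}}\label{sec:complex}

\subsection{The set of small values}
A nonzero function with only positive frequencies cannot have constant argument. We need a uniform version of this fact. Let $I=[-4\sqrt d,4\sqrt d]$.

\begin{lemma}\label{ssv}
For every $\sigma>0$ there is an integer $q$, and then for every $r\in(0,1)$ there is $\gamma_0>0$, with the following property. Let $\lambda$ be a complex measure on $\R$, and let $\lambda'\ne0$ be a finite positive measure with $|\lambda|\le\lambda'$. Let $w$ be a complex number with $|w|\ge\sigma$. Then the set
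$$SSV=\Big\{t\in I:\ \Big|\frac{\psi*\lambda(t)}{\Phi*\lambda'(t)}-w\Big|\le\gamma_0\Big\}$$
can be covered by $q$ intervals of length $r$.
\end{lemma}

\begin{proof}
Multiply $\lambda$ and $w$ by a unimodular constant so that $w>0$. Scale both measures so that $\Phi*\lambda'(0)=1$. By \eqref{Phi}, $c\le\Phi*\lambda'\le C$ on $I$.

Two integrations by parts show that $\psi$ extends to an entire function with $|\psi(t+iu)|\le Ce^{4|u|}\Phi(t)$. So $f=\psi*\lambda$ is entire, and
\begin{equation}\label{class}
|f(t+iu)|\le Ce^{4|u|}(1+t^2),\qquad\operatorname{supp}\widehat{f|_\R}\subset[1/4,4].
\end{equation}
The entire functions satisfying \eqref{class} form a compact family under locally uniform convergence. Indeed, Montel's theorem applies, and the growth bound gives convergence as tempered distributions on $\R$, which preserves the support condition.

To each member $f$ of this family associate the entire function
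$$g(\zeta)=f(\zeta)-\overline{f(\bar\zeta)} .$$
If $g$ vanishes on $I$, then $f$ is real on $\R$. Its spectrum is then symmetric about $0$, which forces $f=0$.

We may assume that $\gamma_0\le\sigma/2$ and that $SSV\ne\emptyset$. Then $\max_I|f|\ge c\sigma$. By compactness, there are $c_\sigma>0$ and a point $t_0\in I$ with $|g(t_0)|\ge c_\sigma$, where $c_\sigma$ does not depend on $\lambda,\lambda',w$. Apply Lemma \ref{blaschke} to $g/c_\sigma$ on the disc of radius $32\sqrt d$ about $t_0$. We get at most $q=q(d,\sigma)$ points $\zeta_j$ such that
$$|g(t)|\ge c'_\sigma\prod_j|t-\zeta_j|,\qquad t\in I .$$
On the other hand, $w$ is real, so on $SSV$ we have $|g|=2|\operatorname{Im}f|\le C\gamma_0$. Choose $\gamma_0$ with $C\gamma_0<c'_\sigma(r/2)^q$. Then every point of $SSV$ is within $r/2$ of some $\zeta_j$.
\end{proof}

\subsection{Moving the direction}

\begin{proof}[Proof of Lemma \ref{nonres}]
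Condition on the first $n$ draws. This fixes $\theta_n$, $A_n$ and all cells up to level $n$. The event in question depends on the later draws only through $\eta=\eta_n$.

For a cell $Q$, let $\tilde f_Q$ and $\tilde m_Q$ be given by \eqref{fm} with $\theta_n$ in place of $\theta$, and let $\rho_Q=\tilde f_Q/\tilde m_Q$. These frozen profiles do not depend on $\eta$. Put
$$U=\pi_{\theta_n}Z+W,\qquad h=A_n(X-X^*).$$
The pair $(Z,U)$ is independent of $\eta$, and $|h|\le4\sqrt d$ by \eqref{diam}. By \eqref{split}, for every $z=(s,x)$,
\begin{equation}\label{shift}
Y-\pi_\theta z=U-\pi_{\theta_n}z+\eta\cdot A_n(X-x).
\end{equation}
We draw two conclusions from this.

First, the last term in \eqref{shift} is $O(10^{-L})$ for $x\in Q_{n-L}$, and it is $\eta\cdot h+O(10^{-L})$ for $x\in Q^*_{n-L}$. By \eqref{Phi}, errors of this size change the two integrals in \eqref{fm} by at most $C10^{-L}$ times the second of them. Hence
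\begin{equation}\label{frozen}
\begin{split}
M_{n-L}&=\rho_{Q_{n-L}}(U)+O(10^{-L}),\\
M^*_{n-L}&=\rho_{Q^*_{n-L}}(U+\eta\cdot h)+O(10^{-L}).
\end{split}
\end{equation}

Second, the last term in \eqref{shift} is at most $4\sqrt d$ in modulus for all $x\in Q_n$. Given $(\eta,Z,U)$, the point $Z^*$ has the density \eqref{cond}. By \eqref{Phi}, this density is at most $C$ times
$$\frac{\Phi(U-\pi_{\theta_n}z)\,|F(z)|}{\tilde m_{Q_n}(U)},\qquad z\in\R\times Q_n,$$
which is a probability density not involving $\eta$. Thus the joint law of $(\eta,Z,U,Z^*)$ is at most $C$ times a law under which $\eta$ keeps its distribution and is independent of $(Z,U,Z^*)$. At the cost of this factor $C$, we may therefore fix $Z,U,Z^*$ with $|h|\ge\sigma$, and estimate the probability in $\eta$ alone.

Take $q$ from Lemma \ref{ssv} for the parameter $\sigma/2$. By Lemma \ref{slabs}, we can choose $r$ so that every slab of half-width $r/\sigma$ contains $\eta$ with probability at most $\beta/(Cq)$. Take the corresponding $\gamma_0$, and let $\gamma=\min(\gamma_0/3,\sigma/2)$. Finally, choose $L$ so that both errors in \eqref{frozen} are at most $\gamma$.

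The number $w=\rho_{Q_{n-L}}(U)$ is now fixed. On our event, $|w|\ge\sigma/2$ and
$$|\rho_{Q^*_{n-L}}(U+\eta\cdot h)-w|\le\gamma_0 .$$
The function $t\mapsto\rho_{Q^*_{n-L}}(U+t)$ is a quotient of the kind considered in Lemma \ref{ssv}, and $\eta\cdot h\in I$. So $\eta\cdot h$ lies in one of $q$ fixed intervals of length $r$. As $|h|\ge\sigma$, this puts $\eta$ in one of $q$ fixed slabs of half-width $r/\sigma$. The lemma follows.
\end{proof}

\section{{\bf Some standard lemmas}}\label{sec:lemmas}

Three elementary facts were used above. The first is a form of the Blaschke estimate in \cite{BV}. The other two concern cascades.

\subsection{A Blaschke estimate}

\begin{lemma}\label{blaschke}
Let $g$ be holomorphic near the closed unit disc, with $|g(0)|\ge1$ and $|g|\le H$ on the disc. Let $\zeta_1,\dots,\zeta_k$ be its zeros in $|\zeta|\le1/2$, listed with multiplicity. Then $k\le\log_2H$, and
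$$|g(\zeta)|\ge H^{-2}\prod_{j=1}^k\frac{|\zeta-\zeta_j|}2,\qquad|\zeta|\le1/4 .$$
\end{lemma}

\begin{proof}
Let $b(\zeta)=\prod_j(\zeta-\zeta_j)/(1-\bar\zeta_j\zeta)$ and $G=g/b$. The maximum principle gives $|G|\le H$, while $|G(0)|\ge2^k$. This bounds $k$. The function $\log(H/|G|)$ is nonnegative and harmonic for $|\zeta|<1/2$, and it is at most $\log H$ at $0$. By Harnack's inequality it is at most $3\log H$ for $|\zeta|\le1/4$. So $|G|\ge H^{-2}$ there. It remains to note that $|1-\bar\zeta_j\zeta|\le2$.
\end{proof}

\subsection{Cascades avoid slabs}

\begin{lemma}\label{slabs}
The limit of a $\kappa$-cascade lies in a given slab of half-width $\kappa^j$ with probability at most $(1-\kappa)^j$.
\end{lemma}

\begin{proof}
We use induction, the case $j=0$ being trivial. By (b), the slab misses $h^{(1)}(\B)$ with probability at least $\kappa$. By (a), its preimage under $h^{(1)}$ is a slab of half-width at most $\kappa^{j-1}$. Apply the induction hypothesis to $\eta_1$.
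\end{proof}

\subsection{Where to find cascades}
A nonempty closed set $S\subset\R^d$ is \emph{hyperplane diffuse} if there are $b,r_0\in(0,1)$ such that, for all $y\in S$ and $r\le r_0$, the set $S\cap B(y,r)$ lies in no slab of half-width $br$.

\begin{lemma}\label{examples}
A self-affine measure whose support lies in no hyperplane is a cascade measure. Every hyperplane diffuse set carries a cascade measure.
\end{lemma}

\begin{proof}
In the first case we may rescale so that $\varphi_i(\B)\subset\B$ for all $i$. The support $K$ contains $d+1$ affinely independent points, so for some $b>0$ it lies in no slab of half-width $b$. Choose $k$ so that all $k$-fold compositions of the $\varphi_i$ have Lipschitz constant at most $\min(1/10,b/4)$. Use these compositions, with the product weights, as the pattern at every step. For any hyperplane, some point of $K$ is at distance more than $b$ from it. An ellipsoid of the pattern containing that point stays at distance more than $b/2$. So this is a $\kappa$-pattern for small $\kappa$, and the law of $\theta$ is the given measure.

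In the second case we use balls centred on $S$, starting with one of radius $r_0$. Given $B(y,r)$, take a maximal $(br/10)$-separated subset of $S\cap B(y,r/2)$. Let the children be the balls of radius $br/10$ about its points, with equal weights. Their number is bounded in terms of $b$ and $d$. For any hyperplane, some point of $S\cap B(y,r/2)$ is at distance more than $br/2$ from it. So some child is at distance more than $3br/10$. After rescaling $B(y,r)$ to $\B$, the children form a $\kappa$-pattern with $\kappa=\kappa(b,d)$. The limit point belongs to $S$ because $S$ is closed.
\end{proof}

\section{{\bf Discussion}}\label{discu}

\subsection{The threshold cannot be lowered}
Let $K_q\subset[0,1]$ consist of the numbers that have a base $2q$ expansion with digits in $\{0,\dots,q-1\}$. Placed on a line, it is a self-similar subset of $\R^d$ of dimension $\log q/\log(2q)$, which tends to $1$. The set $K_q-K_q$ is covered by $(2q-1)^n$ intervals of length $2(2q)^{-n}$, so $\Delta(K_q)$ has length zero. We do not decide what happens when $\dim K=1$ exactly, nor whether $\Delta(K)$ must contain an interval when $\dim K>1$.

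\subsection{Difficulties for more general sets}
Some hypothesis on the pins is necessary. By Theorem \ref{main2}, Falconer's lattice examples of dimension between $1$ and $d/2$ carry no cascade measure.

It is natural to ask whether every Ahlfors regular set of dimension greater than $1$ has a distance set of positive length. We have proved this when the set contains a subset that is diffuse in its affine hull. In general, a regular set can stay extremely close to hyperplanes over very long ranges of scales. Then no uniform $\kappa$ need exist, and our argument does not apply.

\subsection{Where the exponent comes from}
The gain in Theorem \ref{freq} is proportional to $p-1=\Lambda/n$, so it is worth recording the order of the choices. From $\e$ we get $\Lambda$ and $\delta$. These determine $L_0$ and $\ell$, then $\sigma$ and $\beta$, then the number of zeros $q$, then $r$, $\gamma$ and $L$, and at last $N$ and $n$. The only ineffective step is the normal family argument in Lemma \ref{ssv}. Even with that step made explicit, the resulting $p$ would be very close to $1$. We do not know the best $p$ even for the middle-third Cantor measure.

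\end{document}
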